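\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\id{\mathop{\rm id}\nolimits}

\title{Outer conjugacy of free actions on Cantor minimal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Connes--Krieger theorem for minimal homeomorphisms of the Cantor set: among the homeomorphisms which normalize the topological full group and act freely on the orbit space, the action on the invariant measures is a complete invariant of outer conjugacy. No exceptional set is discarded. The result comes from a classification of cocycles with minimal kernel and values in an arbitrary countable group, on \'etale equivalence relations of finite dynamic asymptotic dimension. We apply it to polycyclic groups and to automorphisms of AF relations with the Rohlin property.
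\end{abstract}

\maketitle

\section{Introduction}

Let $[\varphi]$ be the full group of an ergodic measure preserving transformation $\varphi$, and $N[\varphi]$ its normalizer. Elements $\alpha,\beta\in N[\varphi]$ are outer conjugate if $h\alpha h^{-1}\in[\varphi]\beta$ for some $h\in N[\varphi]$. Connes and Krieger \cite{CK} showed that the outer period and the action on the invariant measure form a complete invariant. This was extended to actions of amenable groups in \cite{BG}, and a proof by the intertwining method of Evans and Kishimoto \cite{EK} was given in \cite{Mas}.

For a minimal homeomorphism $\varphi$ of the Cantor set, the counterpart of Dye's theorem is due to Giordano, Putnam and Skau \cite{GPS1}: the invariant measures determine the orbit relation. The same holds for $\Z^d$ \cite{GMPS}. The normalizers of $[\varphi]$ and of the topological full group $[[\varphi]]$ were studied in \cite{GPS2}, where the analogue of the Connes--Krieger invariant was introduced. This leaves the outer conjugacy problem: does that invariant classify? Cocycles have been classified modulo meagre sets \cite{GK}, but we know of no classification of actions of an infinite group in which the conjugating map is a homeomorphism and every orbit is respected. We give one here. As in ergodic theory, it is best stated for cocycles.

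Let $S$ be a second countable \'etale equivalence relation on a Cantor set $X$. A \emph{bisection} is a homeomorphism $\gamma$ between clopen sets whose graph $\{(\gamma x,x)\}$ is compact and open in $S$. For $E\subset S$ compact and open, a set $U\subset X$ is \emph{$E$-bounded} if the equivalence relation on $U$ generated by $E\cap(U\times U)$ is relatively compact in $S$. The relation $S$ has \emph{finite dynamic asymptotic dimension} \cite{GWY} if there is a $d$ such that, for every $E$, the space $X$ is covered by $d+1$ clopen $E$-bounded sets.

For an \'etale relation $R$, let $M(R)$ be the set of invariant probability measures and $M^+(R)$ the cone it spans. We say that $R$ has \emph{comparison} if, whenever $U,U'$ are clopen and $\mu(U)<\mu(U')$ for all $\mu\in M(R)$, some bisection of $R$ maps $U$ into $U'$.

\begin{definition}
Let $G$ be a countable group. A \emph{$G$-system} $(X,S,c)$ consists of an \'etale equivalence relation $S$ of finite dynamic asymptotic dimension on a Cantor set $X$ and a continuous surjective cocycle $c:S\to G$, such that the kernel $R=c^{-1}(e)$ is minimal, has an invariant probability measure, and has comparison.
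\end{definition}

We call $c(y,x)$ the \emph{degree} of the pair $(y,x)$. Since $R$ is minimal and $c$ is onto, $\{y:c(y,x)=g\}$ is an $R$-class for all $x$ and $g$, and hence is dense. The group $G$ acts on $M^+(R)$ by the rule
$$
(g\mu)(\gamma U)=\mu(U)\qquad\mbox{for bisections $\gamma$ of constant degree $g$.}
$$
This action is allowed to scale the total mass. Our main result is the following.

\begin{theorem}\label{main}
Let $(X,S,c)$ and $(Y,T,c)$ be $G$-systems with kernels $R$ and $R'$. The following conditions are equivalent:
\begin{enumerate}
\item There is a homeomorphism $h:X\to Y$ such that $(h\times h)(S)=T$ and $c(hy,hx)=c(y,x)$ for all $(y,x)\in S$.
\item There is a homeomorphism $h_0:X\to Y$ which maps $M^+(R)$ onto $M^+(R')$ and intertwines the actions of $G$ on these cones.
\end{enumerate}
Given $h_0$, one can choose $h$ with $h_*\mu=h_{0*}\mu$ for all $\mu\in M^+(R)$.
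\end{theorem}

Section~2 contains the proof. The map $h$ is not required to respect the \'etale topologies.

\begin{remark}\label{ground}
For trivial $G$ the theorem contains the classification of free minimal actions in \cite{GPS1,GMPS}. That classification proceeds by finding an AF model, and this route is closed when $G=\Z$. Indeed, let $c$ be a continuous $\Z$-valued cocycle on an increasing union of compact open relations $S_n$. The sets $\{x:c(y,x)\ge0\mbox{ for all }(y,x)\in S_n\}$ are closed, non-empty and decreasing, so they have a common point. In a $\Z$-system, however, every degree occurs at every point. Lemma~\ref{exchange} is the new step which deals with such points.
\end{remark}

\begin{corollary}\label{CKcor}
Let $\varphi$ be a minimal homeomorphism of a Cantor set $X$. Let $\alpha,\beta$ be homeomorphisms which normalize $[[\varphi]]$, and assume that no non-zero power of $\alpha$ or $\beta$ maps a $\varphi$-orbit to itself. The following conditions are equivalent:
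\begin{enumerate}
\item There is a homeomorphism $h$ permuting the $\varphi$-orbits such that $h\alpha h^{-1}\in[\varphi]\beta$.
\item There is a homeomorphism $h_0$ of $X$ which permutes the $\varphi$-invariant measures and satisfies $h_{0*}\alpha_*=\beta_*h_{0*}$ on them.
\end{enumerate}
In particular, if $\varphi$ is uniquely ergodic, all such $\alpha$ are outer conjugate.
\end{corollary}

\begin{proof}
By \cite[\S2]{GPS2}, every element of the normalizer of $[[\varphi]]$ is the product of an element of $[[\varphi]]$ and a homeomorphism which conjugates $\varphi$ to $\varphi^{\pm1}$. So we may assume $\alpha\varphi\alpha^{-1}=\varphi^{\pm1}$, and likewise for $\beta$. Then $\varphi$ and $\alpha$ define a free action of $\Z^2$ or of the Klein bottle group, and so do $\varphi$ and $\beta$. Apply Corollary~\ref{poly} with $G=\Z$.
\end{proof}

\begin{remark}
Freeness on the orbit space cannot be weakened to the measure theoretic condition that no non-zero power lies in the full group, already for AF relations; see Example~\ref{shift}. We do not settle the problem for arbitrary elements of $N[\varphi]$. Our method needs an \'etale topology which is preserved by the action and for which the crossed product has finite dimension. In Corollary~\ref{CKcor} this is automatic.

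Several ideas in the proof come from earlier work. Lemma~\ref{transfer} is the argument of Glasner and Weiss \cite{GW}. The alternating small perturbations in Lemma~\ref{embed} follow the pattern of \cite{Kri} and \cite{EK}. Lemma~\ref{retract} is a version of Matui's splitting theorem, and the infinite repetition in Lemma~\ref{absorb} is the device used for absorption in \cite{Mat,Mel}. For free group actions, Lemma~\ref{core}(2) is known from \cite{GJ,CJMST,KJ}. We prove all of these in the form in which we need them.
\end{remark}

\section{Proof of Theorem 1.2}

Fix a $G$-system $(X,S,c)$ with kernel $R$, and a metric on $X$ of diameter at most $1$. For $E\subset S$ write $E[x]=\{y:(y,x)\in E\}$, and $EF$ for the composition of relations. We abbreviate $(h\times h)(E)$ to $h(E)$. Fix symmetric compact open sets $C_1\subset C_2\subset\cdots$ which contain the diagonal $\Delta$ and exhaust $S$. An \emph{$S$-map} is a map $X\to X$ whose graph is compact and open in $S$.

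A set is \emph{$E$-separated} if no two distinct points of it are $E$-related. A \emph{transversal} is an $S$-separated set; it need not meet every class. If $E$ is compact, open and symmetric, then every closed transversal has an $E$-separated neighbourhood, and every clopen set contains a maximal $E$-separated clopen subset.

A \emph{graded relation} is an equivalence relation with a $G$-valued cocycle, without any topology. An \emph{isomorphism} of graded relations is a homeomorphism of the underlying spaces which preserves the relations and the degrees. If $Q$ is a graded relation on $V\subset X$ extending $S|V$, then the relation $S\vee Q$ generated by $S$ and $Q$ is graded in a unique compatible way. A homeomorphism of $X$ is \emph{neutral} if it preserves every $\mu\in M^+(R)$. Uniform limits of neutral homeomorphisms preserve these measures too.

A set is \emph{$\varepsilon$-small} if it lies in a clopen set of measure less than $\varepsilon$ for all $\mu\in M(R)$. A closed set is \emph{thin} if it is null for all $\mu\in M(R)$. By Dini's theorem, clopen sets decreasing to a thin set are eventually $\varepsilon$-small. If $Z$ is thin, then $S[Z]$ is null and meagre, because $G$ acts on $M^+(R)$ and non-zero invariant measures have full support. Closed transversals are thin, because the $R$-classes are infinite.

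A \emph{transfer} is a homeomorphism between clopen sets, with graph in $S$ and of constant degree, which is locally a bisection outside a finite set.

\begin{lemma}\label{transfer}
{\rm(1)} If $Z$ is thin and $O$ is open and non-empty, some bisection of $R$ maps a neighbourhood of $Z$ into $O$.

{\rm(2)} If $U,U'$ are clopen and $(g\mu)(U')=\mu(U)$ for all $\mu\in M^+(R)$, there is a transfer of degree $g$ from $U$ onto $U'$.
\end{lemma}

\begin{proof}
Since $\inf_{\mu\in M(R)}\mu(O)>0$, (1) follows from comparison.

For (2), suppose first that $\mu(U)<(g\mu)(U')$ for all $\mu\ne0$. Partition $U$ into domains of bisections of degree $g$, and use comparison to move their ranges one after another into disjoint subsets of $U'$. This gives a bisection of degree $g$ from $U$ into $U'$.

Now assume equality and $U\neq\emptyset$. Choose $x\in U$ and $x'\in U'$ with $c(x',x)=g$. Take a small clopen neighbourhood $N\subset U$ of $x$, and then a clopen neighbourhood $N'\subset U'$ of $x'$ with $(g\mu)(N')<\mu(N)$ for all $\mu\neq0$. Map $U\setminus N$ into $U'\setminus N'$ by a bisection of degree $g$. The two remainders contain $x$ and $x'$ and satisfy the hypothesis again. Repeat, reversing the roles each time, so that the remainders shrink to $x$ and $x'$. Finally send $x$ to $x'$.
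\end{proof}

\begin{lemma}\label{small}
For compact open $E\subset S$ and $\varepsilon>0$ there is a compact open subrelation $L\subset S$ such that $E[x]\subset L[x]$ outside an $\varepsilon$-small set.
\end{lemma}

\begin{proof}
Fix $N\in\N$. We first observe that any non-empty clopen $B$ has a continuous labelling $\lambda:B\to\{1,\ldots,N\}$ with
\begin{equation}\label{label}
\nu(\lambda^{-1}(t))\le 2\nu(B)/N\qquad\mbox{for all $t$ and all }\nu\in M^+(R).
\end{equation}
Choose a symmetric compact open $D\subset R|B$ containing the diagonal of $B$, with $|D[x]|\ge N$ on $B$. Choose a maximal $D^2$-separated clopen subset of $B$. Attach every point of $B$ to a $D^2$-related point $b$ of this subset, attaching all of $D[b]$ to $b$. This defines a compact open subrelation of $R|B$ whose classes have at least $N$ points. Label each class cyclically.

We may assume that $E$ is symmetric and contains $\Delta$. Cover $X$ by clopen $E^{2N+2}$-bounded sets $X_0,\ldots,X_d$. On $X_i$ the set $E^{2N+2}$ generates a compact open relation, and the sets $E^{N+1}[\kappa]$ are disjoint as $\kappa$ runs over its classes. Choose a clopen set of representatives $b$ of the classes $\kappa(b)$. Partition it into clopen sets $B$ on which
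$$
E^{N+1}[\kappa(b)]=\{\gamma_1b,\ldots,\gamma_mb\},
$$
where the $\gamma_j$ are bisections of constant degree with disjoint ranges and the $E$-distance $t_j$ from $\gamma_jb$ to $\kappa(b)$ is constant. Label each $B$ as in \eqref{label}. Let $L_i$ be the relation with classes $E^{\lambda(b)}[\kappa(b)]$. Declare $x,y$ to be $L$-related if the first $i$ for which they lie in the domain of $L_i$ is the same for both, and they are $L_i$-related.

If $E[x]\not\subset L[x]$, then for some $i$ we have $x=\gamma_jb$ with $\lambda(b)\in\{t_j-1,t_j\}$. For $\mu\in M(R)$, the measure $\mu\circ\gamma_j$ on $B$ is the restriction of an element of $M^+(R)$. By \eqref{label}, these points $x$ form a clopen set of measure at most $4(d+1)/N$.
\end{proof}

\begin{lemma}\label{retract}
Let $P$ be an increasing union of compact open subrelations $P_n\subset S$. Let $Z$ be a closed set such that every $P$-class meets every neighbourhood of $Z$. Then there are $S$-maps $\pi_n$ with graphs in $P$, fixing $Z$ pointwise, such that $\pi_{n+1}\pi_n=\pi_{n+1}$ and:
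\begin{itemize}
\item[(a)] if $P[x]$ misses $Z$ and $y\in P[x]$, then $\pi_nx=\pi_ny$ for large $n$;
\item[(b)] if $P[x]$ meets $Z$, then $\pi_nx$ is eventually a constant point of $Z$.
\end{itemize}
Suppose also that $Z$ is thin, that $Z_1$ is relatively clopen in $Z$, and that $P[z]=S[z]$ for $z\in Z_1$. Then we can arrange that:
\begin{itemize}
\item[(c)] for $z\in Z_1$, the set of $x\in R[z]$ with $\pi_nx=z$ for large $n$ is dense.
\end{itemize}
\end{lemma}

\begin{proof}
Order $X\cong\{0,1\}^{\N}$ lexicographically. Put $V_0=X$, $\pi_0=\id$, $m_0=0$ and $P_0=\Delta$. Suppose that $\pi_n$ is a retraction onto a clopen set $V_n\supset Z$, with graph in $P_{m_n}$. Choose a clopen $V_{n+1}$ with $Z\subset V_{n+1}\subset V_n$, within distance $2^{-n}$ of $Z$. Choose $m_{n+1}>m_n$ with $P_{m_{n+1}}[V_{n+1}]=X$. For $x\in V_n$, take the least $j$ such that $P_{m_j}[x]$ meets $V_{n+1}$, and let $\rho(x)$ be the first point of the intersection. Put $\pi_{n+1}=\rho\pi_n$.

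Let $K$ be a $P_{m_j}$-class. It meets $V_j$, and $\pi_j(K)\subset K$. By induction $\pi_n(K)\subset K$ as long as $K$ meets $V_n$. If $K$ meets $V_n$ but not $V_{n+1}$, then $\rho$ is constant on $K\cap V_n$, so $\pi_{n+1}$ is constant on $K$. This gives (a). If $K$ meets $Z$, then $K\cap V_n=K\cap Z$ for large $n$, which gives (b).

For (c) we modify each step. Choose a $2^{-n}$-dense finite transversal $\{p_1,\ldots,p_k\}$ outside $S[Z]$. Choose disjoint clopen neighbourhoods $O_i$ of $p_i$, of diameter less than $2^{-n}$, whose union $O$ is $P_{m_n}$-separated and satisfies $P_{m_n}[O]\cap Z=\emptyset$. Lemma~\ref{transfer} gives bisections $\phi_i$ of $R$ from a neighbourhood $U$ of $Z_1$ into $O_i$. Since $P$ is open, their graphs lie in $P$ once $U$ is small. Take $V_{n+1}$ disjoint from $P_{m_n}[O]$. For $u\in U\cap V_{n+1}$ redefine $\rho$ to be $u$ on $V_n\cap P_{m_n}[\phi_iu]$, and take $m_{n+1}$ large enough that the graph of $\rho$ lies in $P_{m_{n+1}}$. The previous paragraph still applies, and $\pi_{n+1}\phi_iz=z$ for $z\in Z_1$.
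\end{proof}

We call a non-empty thin set $Z$ a \emph{core} if there are $S$-maps $\pi_n$, fixing $Z$ pointwise and satisfying $\pi_{n+1}\pi_n=\pi_{n+1}$, such that:
\begin{itemize}
\item if $x\notin S[Z]$ and $y\in S[x]$, then $\pi_nx=\pi_ny$ for large $n$;
\item if $x\in S[Z]$, then $\pi_nx$ is eventually a constant point of $Z$.
\end{itemize}
We then write $K_n=\{(x,y):\pi_nx=\pi_ny\}$. These are increasing compact open subrelations.

\begin{lemma}\label{core}
{\rm(1)} Every thin set is contained in a core.

{\rm(2)} There are compact open subrelations $Q_n\subset S$ such that each pair in $S$ lies in $Q_n$ for all large $n$. Given a core, we may take $Q_n\supset K_n$.
\end{lemma}

\begin{proof}
Both parts use one construction. Let $F\subset X$ be closed. Start with $P_0=\Delta$ and $B_0=X$. Suppose that $P_{n-1}$ is a compact open subrelation, and that the clopen set $B_{n-1}$ meets each of its classes exactly once. Let $r:X\to B_{n-1}$ pick the representative. Put $E=P_{n-1}C_nP_{n-1}$. In a way specified below, choose a compact open subrelation $L$ and a clopen set $W_n$ with $E[x]\subset L[x]$ for $x\in F\setminus W_n$.

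The relation $\{(x,y):(rx,ry)\in L\}$ contains $P_{n-1}$ and has a clopen set of representatives $B'\subset B_{n-1}$. Let $B_n$ be a maximal $C_n$-separated clopen subset of $B'$. Join the class of each point of $B'\setminus B_n$ to the class of a $C_n$-related point of $B_n$. This gives a compact open relation $P_n$ with representatives $B_n$, and $C_n[x]\subset P_n[x]$ for $x\in F\setminus W_n$. Put
$$
P=\bigcup_nP_n,\qquad W_n^*=F\cap\bigcap_{j\ge n}W_j,\qquad
Z=\bigcap_nB_n\ \cup\ \bigcup_n\bigl(B_n\cap P_n[W_n^*]\bigr).
$$
Since the $B_n$ decrease, $Z$ is closed, and $Z\subset B_n\cup P_n[W_n^*]$ for every $n$. Every neighbourhood of $Z$ contains some $B_n$, and so meets every $P$-class. If $x\in F$ and $P[x]\ne S[x]$, then $x$ lies in some $W_n^*$, so $P[x]$ meets $Z$.

For (1), take $F=X$ and use Lemma~\ref{small} to make $W_n$ a $2^{-n}$-small set. Each $W_n^*$ is then thin, and $\bigcap_n B_n$ is a transversal, so $Z$ is thin. Add the given thin set to $Z$ and apply Lemma~\ref{retract}.

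For (2), say that $F$ has dimension at most $k$ if, for every $E$, it is covered by $k+1$ clopen $E$-bounded sets. We show by induction on $k$ that there are $Q_n$ which eventually contain each pair in $S|F$.

At stage $n$ of the construction, cover $F$ by $E^2$-bounded clopen sets $X_0,\ldots,X_k$. Let the classes of $L$ be the disjoint sets $E[\kappa]$, where $\kappa$ is a class of the relation generated by $E^2$ on $X_0$, together with the remaining singletons. Put $W_n=X_1\cup\cdots\cup X_k$. If $k=0$, take $Q_n=P_n$.

Let $k\ge1$. For every $j\ge n$, the set $W_n^*$ is covered by $k$ clopen $C_j$-bounded sets. Hence $P_n[W_n^*]$ is covered by $k$ clopen $C_n^2$-bounded sets. The union of a $C_n^2$-bounded set and a $C_n$-separated set is $C_n$-bounded. So $Z$ has dimension at most $k-1$. Take $Q_n'$ for $Z$ by induction, take $\pi_n$ from Lemma~\ref{retract}, and put
$$
Q_n=\{(x,y):(\pi_nx,\pi_ny)\in Q_n'\}.
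$$
If $(x,y)\in S|F$, then either $P[x]=P[y]$ and this class misses $Z$, or both $P[x]$ and $P[y]$ meet $Z$. In either case $(x,y)\in Q_n$ for large $n$.

The case $F=X$ gives the first assertion of (2). Applying the last displayed formula once more, with the maps $\pi_n$ of a core, gives the second.
\end{proof}

A \emph{tower} is a finite family of disjoint clopen \emph{levels} $\gamma_i(B)$, where $B$ is the \emph{base}, $\gamma_0=\id$, and the $\gamma_i$ are transfers. A partition of $X$ into finitely many towers defines a relation with classes $\{\gamma_ib\}$, $b\in B$. We call such a relation \emph{elementary}. It is closed in $X\times X$, and $c$ is locally constant on it. Compact open subrelations of $S$ are elementary. A relatively clopen subrelation of an elementary relation is elementary, and an elementary relation is relatively clopen in any larger one.

A \emph{shuffle} of a tower partition is a homeomorphism $u$ with $u(B)=B$ and $u\gamma_i=\gamma_iu$ on each base $B$. It preserves the elementary relation and its degrees. By subdividing the bases, we can ensure that all shuffles are as close to the identity as we wish. We can also ensure that they preserve finitely many given clopen subsets of $X$ and of the relation.

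Now let $(Y,T,c)$ be a second $G$-system. Call a homeomorphism $h:X\to Y$ \emph{admissible} if it is as in Theorem~\ref{main}(2). Say that $h$ \emph{carries} an elementary relation $M\subset S$ if $h(M)$ is elementary in $T$ and $h$ preserves degrees on $M$.

\begin{lemma}\label{perturb}
Let $N\subset M$ be elementary, and let $h$ be admissible and carry $N$. Then any tower partition for $N$ has a neutral shuffle $u$ such that $hu$ carries $M$.
\end{lemma}

\begin{proof}
Let $B$ be the union of the bases for $N$. Partition $B$ into towers for $M|B$ so that each level lies in one base for $N$. Let $\gamma:U\to\gamma U$ be a level map of one of these towers, of degree $g$. Since $h$ is admissible, Lemma~\ref{transfer} gives a transfer $\gamma':hU\to h\gamma U$ of $T$ of degree $g$. We take $\gamma'=\id$ when $\gamma=\id$. Put $u=h^{-1}\gamma'h\gamma^{-1}$ on $\gamma U$.

The resulting homeomorphism of $B$ preserves the bases for $N$, so it extends to a shuffle. It is neutral because $\gamma$ and $h^{-1}\gamma'h$ act in the same way on invariant measures. The relation $hu(M)$ is generated by $h(N)$ and the maps $\gamma'$. It is therefore elementary, with the right degrees.
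\end{proof}

\begin{lemma}\label{embed}
Let $h_0$ be admissible. There is a homeomorphism $h:X\to Y$, inducing the same map on $M^+(R)$, such that $h(S)\subset T$ and $h$ preserves degrees. Moreover, there is a thin set $Z_0\subset X$ which meets every $S$-class whose image is not a whole $T$-class.
\end{lemma}

\begin{proof}
Fix a core $Z$ of $S$, with $\pi_n$ and $K_n\subset Q_n$ as above. Fix a core of $T$ with maps $\pi_n'$, and let $C_n'$ exhaust $T$. We use the following observation, for both systems:
\begin{equation}\label{star}
\mbox{if $\gamma$ is a transfer, $\{x:\pi_m\gamma x\ne\pi_mx\}$ is $\varepsilon$-small for large $m$.}
\end{equation}
Indeed, outside a small clopen neighbourhood of the exceptional points of $\gamma$, these sets are clopen and decrease to a closed subset of $S[Z]$.

We construct compact open relations $M_j\subset S$ and admissible maps $h_j$ carrying $M_j$, starting with $M_0=\Delta$. We shall have $h_{j+1}=h_ju_j$, where $u_j$ is a neutral shuffle for $M_j\cap M_{j+1}$.

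Suppose that $M_{2n}$ and $h_{2n}$ are given. Let $r$ be the retraction of $Y$ onto the union of the bases of a tower partition for $h_{2n}(M_{2n})$. The relation
$$
L=\{(y,y'):\pi_m'ry=\pi_m'ry'\}
$$
is elementary and contains $h_{2n}(M_{2n})$. By \eqref{star}, for large $m$ we have $C_n'[y]\subset L[y]$ outside a $2^{-n}$-small set. Lemma~\ref{perturb}, applied to $h_{2n}^{-1}$, gives a shuffle $u_{2n}$ for $M_{2n}$ such that $h_{2n+1}^{-1}$ carries $L$. The level maps of $h_{2n+1}^{-1}(L)$ have finitely many exceptional points. Enclose them in a $2^{-n}$-small clopen set which is saturated for this relation. Let $M_{2n+1}$ be $M_{2n}$ on this set and $h_{2n+1}^{-1}(L)$ off it. Then $M_{2n+1}$ is compact and open, contains $M_{2n}$, and is carried by $h_{2n+1}$.

Next use \eqref{star} to choose $m_n$, larger than its predecessors, such that $M_{2n+1}[x]\subset K_{m_n}[x]$ outside a $2^{-n}$-small set. Put $M_{2n+2}=Q_{m_n}$. Lemma~\ref{perturb}, applied to $M_{2n+1}\cap M_{2n+2}\subset M_{2n+2}$, gives $u_{2n+1}$.

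The relation $N_n=M_{2n+1}\cap K_{m_n}$ lies in every $M_j$ with $j\ge2n+1$. We choose the tower partitions so fine that:
\begin{itemize}
\item $u_j$ preserves $M_k\cap\cdots\cap M_{j+1}$ for $k\le j$;
\item $u_j$ preserves $N_n$ for $2n+1\le j$;
\item $h_j$ and $h_j^{-1}$ converge uniformly.
\end{itemize}
Let $h=\lim h_j$. A pair $(x,y)\in S$ of degree $g$ lies in $M_j$ for all $j\ge k$, for some $k$. For $j>k$, the pair $u_k\cdots u_{j-1}(x,y)$ then lies in $M_k\cap c^{-1}(g)$. Hence $h(x,y)$ lies in the compact set $h_k(M_k\cap c^{-1}(g))\subset T\cap c^{-1}(g)$.

Similarly $h(N_n)=h_{2n+1}(N_n)$. So $C_n'[y]\subset h(S)[y]$ outside a $3\cdot2^{-n}$-small clopen set $Y_n$. Every $y$ with $h(S)[y]\ne T[y]$ therefore lies in one of the thin sets $\bigcap_{n\ge k}Y_n$. Fix $x_0\in X$. By Lemma~\ref{transfer}, a bisection of $R$ moves $h^{-1}(\bigcap_{n\ge k}Y_n)$ into the ball of radius $1/k$ about $x_0$. Let $Z_0$ consist of these images, for all $k$, together with $x_0$.
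\end{proof}

It remains to remove the difference between $h(S)$ and $T$. In the next two proofs we use the following terminology. Let $E\subset S$ be compact and open, and suppose that finitely many clopen subsets of $X$ and compact open subsets of $S$ are given. A clopen set $O$ is \emph{uniform} for $E$ and these sets if:
\begin{itemize}
\item $E[u]=\{\gamma_1u,\ldots,\gamma_ku\}$ for $u\in O$, where the $\gamma_i$ are bisections on $O$ of constant degree with disjoint ranges;
\item membership of $\gamma_iu$, or of $(\gamma_iu,\gamma_ju)$, in the given sets does not depend on $u\in O$.
\end{itemize}
Every sufficiently small clopen neighbourhood of a point is uniform.

\begin{lemma}\label{exchange}
Let $Z$ be a core. There are a subrelation $B\subset S$ and a neutral involution $\sigma$ of $X$ such that:
\begin{enumerate}
\item $B[x]=S[x]$ for $x\notin S[Z]$, and every $B$-class in $S[Z]$ contains exactly one point of $Z$;
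\item $\sigma$ is an automorphism of the graded relation $B$;
\item $\sigma(Z)$ is a transversal for $S$, disjoint from $S[Z]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $S$-maps $a_n$ fixing $Z$ pointwise, increasing compact open subrelations $N_n$, and commuting involutions $\tau_n$ with compact open graphs in $N_n\cap R$. The maps $\tau_1,\ldots,\tau_n$ will preserve every fibre of $a_n$. Start with $a_0=\id$ and $N_0=\Delta$.

At stage $n$ write $N=N_{n-1}$ and put
$$
b_n=\pi_na_{n-1},\qquad F_n=\{(x,y):b_nx=b_ny\},
$$
$$
P_n(u)=b_n^{-1}(u),\qquad D_n(u)=NC_nN[P_n(u)].
$$
The map $b_n$ is the identity near $Z$. Choose a symmetric compact open $E\supset C_n$ with $NC_n[D_n(u)]\subset E[u]$ for all $u$. Cover $Z$ by disjoint clopen sets $O$ which are uniform for $E$, with respect to $N$, $F_1,\ldots,F_n$, the graphs of $b_n,\tau_1,\ldots,\tau_{n-1}$, and the clopen sets $H_1,\ldots,H_{n-1}$ defined below. We also require that the ranges of the $\gamma_i$ have diameter less than $2^{-n}$.

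Choose one point in each $O$ so that these points form a transversal outside $S[Z]$. By Lemma~\ref{transfer} we can map a neighbourhood of $Z\cap O$ into an arbitrarily small neighbourhood of the chosen point. We thus obtain a clopen $U$ with $Z\subset U\subset\bigcup O$ and a bisection $\phi$ of $R$ on $U$ such that $\phi(U\cap O)\subset O$ and
\begin{equation}\label{apart}
\mbox{the sets $E[\phi u]$, $u\in U$, are disjoint from each other and from $E[U]$.}
\end{equation}
For $u\in U\cap O$ and $\gamma_iu\in P_n(u)$, let $\tau_n$ exchange $\gamma_iu$ with $\gamma_i\phi u$. Let $\tau_n$ be the identity elsewhere. Thus $\tau_n$ exchanges the fibres $P_n(u)$ and $P_n(\phi u)$, has degree $e$, and moves points by less than $2^{-n}$. By uniformity it commutes with the earlier $\tau_j$. It also preserves the earlier $H_j$, and preserves $F_k\cap\cdots\cap F_n$ with its degrees for each $k\le n$. Put $H_n=b_n^{-1}(\phi U)$ and
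$$
a_n(x)=\begin{cases}u&\mbox{if $x\in D_n(\phi u)$ with $u\in U$},\\ b_n(x)&\mbox{otherwise.}\end{cases}
$$
The sets $D_n(\phi u)$ are $N$-saturated, and by \eqref{apart} they miss $C_n[Z]$ and $b_n^{-1}(U)$. It follows that $a_n$ fixes $Z$ and that $\tau_1,\ldots,\tau_n$ preserve its fibres.

Say that a pair is \emph{cut at stage $n$} if, for some $u\in U$, exactly one of its members lies in $D_n(\phi u)$. Let $N_n$ be generated by $N$, the graph of $\tau_n$, and the pairs of $C_n$ which are cut at stage $n$. These generators form a compact open set, and we must check that $N_n$ is compact.

Let $\kappa$ be an $N$-class meeting $b_n^{-1}(U)$. For each $u\in U$ with $\kappa\cap P_n(u)\neq\emptyset$, the set $\kappa^u=\{\gamma_i\phi u:\gamma_iu\in\kappa\}$ is an $N$-class. By \eqref{apart} and uniformity, it meets the support of $\tau_n$ exactly in $\tau_n(\kappa\cap P_n(u))$. So $N$ and $\tau_n$ generate the classes $\kappa\cup\bigcup_u\kappa^u$, and leave the other $N$-classes unchanged. On the other hand, both members of a cut pair of $C_n$ have their $N$-classes in $E[\phi u]\setminus N[P_n(\phi u)]$, for a single $u$. This set misses the support of $\tau_n$ and is disjoint from the corresponding sets for other $u$. Hence $N_n$ lies in a fixed power of its generating set, and is compact. This completes the construction.

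A pair of $C_k$ is cut at no more than one stage $n\ge k$. Indeed, it then belongs to $N_n$, and the later sets $D_m(\cdot)$ are $N_n$-saturated. Define
$$
B=\{(x,y):(x,y)\in F_n\mbox{ for all large }n\}.
$$

If $x\in C_k[Z]$, then $a_nx=b_nx=\pi_na_{k-1}x$ for $n\ge k$. This is eventually a constant point of $Z$, while $b_nz=z$ for $z\in Z$. Now let $(x,y)\in S$ with $x\notin S[Z]$, and choose $k$ so that the pair is not cut at any stage $n\ge k$. If $x$ and $y$ lie in the same $D_n(\phi u)$ for some $n\geq k$, then $a_nx=a_ny$, and this equality persists. Otherwise $b_nx=\pi_na_{k-1}x$ and $b_ny=\pi_na_{k-1}y$ for $n\ge k$, and these agree for large $n$ because $Z$ is a core. This proves (1).

The involutions $\sigma_n=\tau_1\cdots\tau_n$ converge uniformly to a neutral involution $\sigma$. Suppose that $(x,y)$ has degree $g$ and lies in $F_n$ for all $n\ge k$. Then $\tau_k\cdots\tau_n(x,y)$ lies in $F_k\cap c^{-1}(g)$ for all $n\geq k$. The map $\sigma_{k-1}$ preserves every $F_k$-class and has degree $e$. Passing to the limit gives $\sigma(x,y)\in F_k\cap c^{-1}(g)$. This holds for all large $k$, which proves (2).

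For $z\in Z$ we have $\sigma_{n-1}z\in P_n(z)$, so $\sigma_nz\in H_n$. The later $\tau_m$ preserve $H_n$, so $\sigma z\in H_n$. Since $H_n$ misses $C_n[Z]$, we get $\sigma z\notin S[Z]$. Finally, $\sigma(Z)$ is $B$-separated by (1) and (2), and $B$ agrees with $S$ outside $S[Z]$. This proves (3).
\end{proof}

\begin{lemma}\label{swap}
Let $A\subset S$ be an open subrelation. Let $V,W$ be disjoint closed sets such that $V\cup W$ is $A$-separated and $(A\cap R)[x]$ is dense for every $x\in V\cup W$. Let $H$ be an $F_\sigma$ set disjoint from $A[V\cup W]$. Then every homeomorphism $f:W\to V$ extends to a neutral involutive automorphism $\sigma$ of the graded relation $A$, with $\sigma x\in(A\cap R)[x]$ for $x\in H$.
\end{lemma}

\begin{proof}
Exhaust $A$ by increasing symmetric compact open sets $E_n\supset\Delta$, and $H$ by increasing closed sets $H_n$. We construct increasing compact open relations $N_n\subset A$, each with a tower partition, and commuting involutions $\tau_n$ with compact open graphs in $N_n\cap R$. Writing $\sigma_n=\tau_1\cdots\tau_n$, we require:
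\begin{itemize}
\item[(i)] $\sigma_nw$ and $fw$ lie in the same level, for every $w\in W$;
\item[(ii)] the towers meeting $V$ have levels of diameter at most $2^{-n}$, and shuffles supported on these towers preserve $N_j$ and commute with $\tau_j$ for $j\le n$.
\end{itemize}
Start with $N_0=\Delta$ and the single level $X$.

Given stage $n$, put $F=N_nE_{n+1}N_n$. The set $\sigma_n(W)\cup V$ is closed and $A$-separated. It therefore has a clopen neighbourhood $O$ such that the sets $F[x]$, $x\in O$, are pairwise disjoint and miss $H_{n+1}$. Partition $W$ into small clopen pieces $q$. Choose pairwise disjoint clopen sets $O_q\supset\sigma_n(q)$ and $O_q'\supset f(q)$ inside $O$, with $O_q$ and $O_q'$ in the same level. Take them uniform for $F$, with respect to the levels, the $N_j$ and the graphs of the $\tau_j$, and with ranges of diameter at most $2^{-n-1}$.

By density, finitely many bisections of $A\cap R$ combine to a map $\phi_1$ from a neighbourhood of $\sigma_n(q)$ into $O_q'$. Since $\sigma_n(q)$ is $A$-separated, $\phi_1$ is injective on a smaller neighbourhood. Likewise we find $\phi_2$ from a neighbourhood of $f(q)$ into $O_q$. The saturations of $\sigma_n(q)$ and $f(q)$ are disjoint. So, after shrinking the neighbourhoods, $\phi=\phi_1\cup\phi_2^{-1}$ is a bisection from a set $U_q$ onto a set $U_q'$, with
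$$
\sigma_n(q)\subset U_q\subset O_q,\qquad f(q)\subset U_q'\subset O_q'.
$$
Let $\tau_{n+1}$ be the shuffle which exchanges the $N_n$-classes of $x$ and $\phi x$ for $x\in\bigcup_q U_q$, and fixes all other classes. Let the classes of $N_{n+1}$ be the sets $F[x]\cup F[\phi x]$ and the remaining $N_n$-classes. The new classes form towers with bases $U_q'$, and (i) and (ii) hold again.

The limit $\sigma$ of the $\sigma_n$ is a neutral involution, and it extends $f$ by (i). If $(x,y)\in E_n$ and $\tau_n$ moves $x$ or $y$, then $(x,y)\in N_n$. Hence every pair in $A$ is either fixed by all but finitely many $\tau_m$, or belongs to some $N_n$, which all later $\tau_m$ preserve with its degrees. In both cases $\sigma$ maps it to a pair in $A$ of the same degree. Finally, a point of $H$ is fixed by all but finitely many $\tau_m$.
\end{proof}

\begin{lemma}\label{copy}
Let $(X',S',c)$ be a $G$-system, $O\subset X$ a non-empty open set, and $H\subset X$ a meagre set. Then the graded relation $S'$ is isomorphic to $S|V$ for some thin set $V\subset O\setminus H$.
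\end{lemma}

\begin{proof}
We may assume that $H$ is $S$-saturated and is the union of increasing closed sets $H_n$. Take $Q_n\subset S'$ from Lemma~\ref{core}, and tower partitions ${\mathcal P}_n$ for $Q_n$, each refining the previous one, with mesh tending to $0$. A \emph{link} is the graph of the canonical map between two levels of one tower. We may assume that each link of ${\mathcal P}_n$ is either \emph{old}, meaning contained in a link of ${\mathcal P}_{n-1}$, or disjoint from $Q_{n-1}$.

We choose maps $f_n:X'\to O\setminus H$ which are constant on the levels of ${\mathcal P}_n$ and take distinct values on distinct levels. Two levels are to have $S$-related images exactly when they lie in the same tower, and the degree is then to be that of their link. In addition:
\begin{itemize}
\item $f_n$ is as close as we wish to $f_{n-1}$;
\item the image of an old link is as close as we wish, in $S$, to the image of the link containing it;
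\item the image of any other link is outside $C_n$.
\end{itemize}
To achieve this, assign to the towers of ${\mathcal P}_n$ distinct $S$-classes outside $H$. In each tower, group the levels which are joined by old links. The $f_{n-1}$-image of a group is a finite subset of one $S$-class. Using bisections, we translate it slightly into the assigned class, one group after another. The translate is determined by the position of one point. Since the points of any prescribed degree are dense, we can choose this point to give the correct degree relative to the groups already placed, and so that no new point is $C_n$-related to them.

If the tolerances decrease fast enough, $f_n$ converges uniformly to a continuous injection $f$ with the following properties, for all $n$:
\begin{itemize}
\item the image $V$ lies in $O$, misses $H_n$, and is $2^{-n}$-small;
\item $f(x,y)\in C_n$ implies $f_n(x,y)\in C_n$;
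\item if $(x,y)\in Q_j$ for all large $j$, then $f_j(x,y)$ converges in $S$.
\end{itemize}
For the second property, note that $C_n$ is closed in $X\times X$. The third shows that $f(S')\subset S$, with degrees preserved. Conversely, suppose $f(x,y)\in C_k$. For each $n>k$, the levels containing $x$ and $y$ are then joined by an old link. These links are compact and decreasing, and their intersection is $\{(x,y)\}$. Hence $(x,y)\in S'$.
\end{proof}

\begin{lemma}\label{absorb}
Let $Z$ be a core and $V$ a closed transversal disjoint from $S[Z]$. Let $Q$ be a graded relation on $V$ which is isomorphic to the restriction of some $G$-system to a closed set. Then there is a neutral isomorphism of $S\vee Q$ onto $S$.
\end{lemma}

\begin{proof}
Choose $p\notin S[Z\cup V]$. By Lemma~\ref{copy}, choose successively thin sets $V_i$, within distance $1/i$ of $p$, with $S|V_i\cong Q$. We choose them so that the saturations of $Z,V,\{p\},V_1,V_2,\ldots$ are pairwise disjoint. The set $Z_1=\{p\}\cup\bigcup_iV_i$ is thin.

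Apply Lemma~\ref{retract}, including (c), to the relations $K_n$ of the core and the set $Z\cup Z_1$. Let $A$ be the open subrelation of pairs identified by one of the resulting maps. Then $Z_1$ is $A$-separated, and $(A\cap R)[z]$ is dense for $z\in Z_1$. Outside $S[Z\cup Z_1]$ we have $A=S$, and outside $S[Z]$ we have $S=A\vee S|Z_1$.

By Mycielski's theorem \cite[19.1]{Kec} there is a Cantor transversal disjoint from the meagre set $S[Z\cup Z_1\cup V]$. It contains a closed set $W$ homeomorphic to $V\cup Z_1$. Apply Lemma~\ref{swap} twice with $H=S[Z]$, first to move $V\cup Z_1$ onto $W$ and then to move $W$ onto $Z_1$. We obtain a neutral automorphism $\theta$ of $A$ which fixes $p$ and restricts to isomorphisms
$$
Q\to S|V_1,\qquad S|V_i\to S|V_{i+1}\quad(i\ge1).
$$
It maps $S[Z]$ onto itself and moves each point of $S[Z]$ within its $R$-class, so it preserves $S$ and $c$ there. On the complement it maps $A\vee Q\vee S|Z_1$ onto $A\vee S|Z_1$. Hence $\theta(S\vee Q)=S$.
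\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (1). Then $h(R)=R'$, and $h$ conjugates a bisection of degree $g$ to a countable union of Borel restrictions of bisections of degree $g$. The same holds for $h^{-1}$. So $h$ is admissible.

Assume (2). By Lemma~\ref{embed} we may suppose that $X=Y$, that $S\subset T$ with the same cocycle, and that $M^+(R)=M^+(R')$. We may also suppose that a thin set $Z_0$ meets every $S$-class which is not a $T$-class. Let $Z'$ be a core of $T$, and let $Z$ be a core of $S$ containing $Z_0\cup Z'$. Then $S[Z]$ is $T$-saturated, and $S=T$ outside it.

Take $B$ and $\sigma$ from Lemma~\ref{exchange}, applied to $S$ and $Z$. We have
$$
S=B\vee S|Z,\qquad T=B\vee T|Z .
$$
The set $V=\sigma(Z)$ is a transversal for both $S$ and $T$, and it misses $S[Z]\supset T[Z']$. Since $\sigma$ is an involution preserving $B$, it is an isomorphism from
$$
T\vee\sigma(S|Z)=B\vee T|Z\vee\sigma(S|Z)
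$$
onto
$$
B\vee\sigma(T|Z)\vee S|Z=S\vee\sigma(T|Z).
$$
Lemma~\ref{absorb}, applied to $T$ and to $S$ with their own \'etale topologies, now gives
$$
T\ \cong\ T\vee\sigma(S|Z)\ \cong\ S\vee\sigma(T|Z)\ \cong\ S .
$$
All three isomorphisms are neutral, which proves the last assertion of the theorem.
\end{proof}

\section{Actions of a countable group}

Let $R$ be a minimal \'etale equivalence relation on a Cantor set $X$, with comparison and with $M(R)\ne\emptyset$. Its full group $[R]$ consists of the homeomorphisms whose graphs lie in $R$. Let $\alpha$ be an action of $G$ by automorphisms of the \'etale relation $R$. We call $\alpha$ \emph{free} if $\alpha_gx\notin R[x]$ for all $x\in X$ and $g\ne e$. In that case
$$
R\rtimes_\alpha G=\bigsqcup_{g\in G}\{(y,x):(y,\alpha_gx)\in R\}
$$
is an \'etale equivalence relation, each piece carrying the topology of $R$. The index $g$ is a continuous cocycle with kernel $R$, and $g\mu=(\alpha_g)_*\mu$.

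\begin{proposition}\label{outer}
Let $\alpha$ and $\beta$ be free actions of $G$ on relations $(X,R)$ and $(Y,R')$ as above. Assume that both crossed products have finite dynamic asymptotic dimension. The following conditions are equivalent:
\begin{enumerate}
\item There are a homeomorphism $h:X\to Y$ with $h(R)=R'$ and elements $w_g\in[R']$ such that $h\alpha_gh^{-1}=w_g\beta_g$ for all $g\in G$.
\item Some homeomorphism $X\to Y$ maps $M(R)$ onto $M(R')$ and intertwines $\alpha_*$ with $\beta_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
A homeomorphism $h$ is an isomorphism of the graded crossed products exactly when $h(R)=R'$ and $h\alpha_gh^{-1}y\in R'[\beta_gy]$ for all $g$ and $y$. So this is a case of Theorem~\ref{main}.
\end{proof}

The elements $w_g$ automatically form a $\beta$-cocycle, so (1) is cocycle conjugacy. For polycyclic groups the hypotheses hold automatically. We obtain a relative version of the theorem of \cite{GMPS}, in which the orbits of a normal subgroup and the action on their quotient are also respected.

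\begin{corollary}\label{poly}
Let $\Gamma$ and $\Gamma'$ be polycyclic groups acting freely on Cantor sets $X$ and $Y$. Let $p:\Gamma\to G$ and $p':\Gamma'\to G$ be surjective homomorphisms whose kernels $N$ and $N'$ act minimally. The following conditions are equivalent:
\begin{enumerate}
\item There is a homeomorphism $h:X\to Y$ with $h(p^{-1}(g)x)=p'^{-1}(g)h(x)$ for all $g\in G$ and $x\in X$.
\item Some homeomorphism $X\to Y$ maps the $N$-invariant probability measures $G$-equivariantly onto the $N'$-invariant ones.
\end{enumerate}
\end{corollary}

\begin{proof}
Free actions of polycyclic groups on the Cantor set have finite dynamic asymptotic dimension and are almost finite \cite[Theorem~1.3 and Corollary~1.5]{CJMST}. Almost finite free minimal actions have comparison \cite[Theorem~9.2]{Ker}. Apply the first fact to $\Gamma$ and both facts to $N$, which is amenable and so has an invariant measure. It follows that the orbit relation of $\Gamma$, with $c(\gamma x,x)=p(\gamma)$, is a $G$-system. The same holds for $\Gamma'$, and Theorem~\ref{main} applies.
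\end{proof}

\section{Outer conjugacy classes of actions of $\Z$}

We turn to a minimal AF relation $R=\bigcup_n R_n$, where the $R_n$ are increasing compact open subrelations. Limits of uniform measures on $R_n$-classes are invariant. Hence $M(R)\neq\emptyset$. Moreover, if $\mu(U)<\mu(U')$ for all $\mu\in M(R)$, then for large $n$ every $R_n$-class has more points in $U'$ than in $U$. So $R$ has comparison.

We use the two-tower form of the Rohlin property for AF algebras \cite{BK}, with the projections taken in the diagonal. An automorphism $\alpha$ of the \'etale relation $R$ has the \emph{Rohlin property} if, for all $n$ and $k$, there is a partition of $X$ into $R_n$-saturated clopen sets $E_{ij}$, where $i=0,1$ and $0\le j<k+i$, such that
$$
\alpha(E_{ij})=E_{i,j+1}\qquad(j<k+i-1).
$$
The union of the two top levels is then mapped onto the union of the two bottom levels.

\begin{corollary}
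Let $\alpha$ and $\beta$ be automorphisms of a minimal AF relation $R$ with the Rohlin property, and suppose that $\alpha_*=\beta_*$ on $M(R)$. Then there are $w\in[R]$ and a homeomorphism $h$ with $h(R)=R$ such that $h\alpha h^{-1}=w\beta$ and $h_*=\id$ on $M(R)$.
\end{corollary}

\begin{proof}
A point needs at least $k$ steps to return to its own level, and the levels are $R_n$-saturated. Hence $\alpha$ is free. By Theorem~\ref{main} and the proof of Proposition~\ref{outer}, it suffices to show that $R\rtimes_\alpha\Z$ has finite dynamic asymptotic dimension, since the same argument applies to $\beta$.

Every compact subset of the crossed product lies in a set
$$
E=\{(y,x):(y,\alpha^mx)\in R_n\mbox{ for some }|m|\le r\}.
$$
Take Rohlin towers for $n$ and $k=5r+5$. Let $X_0$ be the union of the levels $E_{ij}$ with $r\le j<k-r$, and let $X_1$ be its complement. On $E_{ij}$ put $s=j$ if $j<k-r$, and $s=j-k-i$ otherwise. If $(y,x)\in E$ and both points lie in $X_0$, or both lie in $X_1$, then $c(y,x)=s(y)-s(x)$.

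The map $x\mapsto\alpha^{-s(x)}x$ therefore takes all such pairs into $\bigcup_{|j|\le k}\alpha^j(R_n)$. This set is contained in a single $R_{n'}$. Since $s$ is bounded, $X_0$ and $X_1$ are $E$-bounded.
\end{proof}

We do not know whether every free automorphism of a minimal AF relation has the Rohlin property in this sense.

\begin{example}
Let $X$ be the group of $2$-adic integers and $\varphi(x)=x+1$. For $a\in X\setminus\Q$, the translation $\alpha_a(x)=x+a$ commutes with $\varphi$ and acts freely on $X/\Z$. By Corollary~\ref{CKcor}, all the $\alpha_a$ are outer conjugate in $N[\varphi]$. Thus for any two such $a,a'$ there is a homeomorphism $h$ of $X$ with
$$
h(x+\Z)=h(x)+\Z,\qquad h(x+a)\in h(x)+a'+\Z\qquad(x\in X).
$$
By contrast, the normalizer of $[[\varphi]]$ is generated by $[[\varphi]]$ and the maps $x\mapsto\pm x+b$. So $h$ can be chosen to normalize $[[\varphi]]$ only if $a'\in\pm a+\Z$. This shows that Theorem~\ref{main} becomes false if $h$ is required to preserve the \'etale topologies.
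\end{example}

\begin{example}\label{shift}
Let $X=\{0,1\}^{\Z}$, and let $R$ be the relation of agreeing in all but finitely many coordinates. It is a minimal AF relation with a unique invariant probability measure. The shift $\alpha$ is an automorphism of $R$ which preserves this measure, and no non-zero power of $\alpha$ lies in the measurable full group. So $\alpha$ and $\alpha^2$ are outer conjugate in the measurable sense by \cite{CK}.

However, $\alpha^n$ fixes the class of $x$ exactly when both tails of $x$ are eventually $n$-periodic. Thus $\alpha$ fixes $4$ classes and $\alpha^2$ fixes $16$. They are therefore not outer conjugate by a homeomorphism, and the freeness hypothesis in Proposition~\ref{outer} cannot be replaced by outerness.
\end{example}

\end{document}
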